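\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amssymb}
\usepackage[ruled,noline,linesnumbered,noend]{algorithm2e}
\DontPrintSemicolon

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Alg}{\textsf{RESERVE}}
\newcommand{\Upd}{\textsf{Update}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}{Problem}

\begin{document}

\title{Lazy on-line matching with few restarts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In lazy on-line bipartite matching a task may run on several servers at once and give some of them up later.
We study this model when every task may be started $k$ times.
Without laziness, no deterministic algorithm has competitive ratio above $1-1/(k+1)$.
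We give a deterministic lazy algorithm with ratio $1-2^{-\Omega(\sqrt k)}$, which also assigns every server at most $k$ times.
No deterministic lazy algorithm does better than $1-2^{-O(k)}$.
In particular, a maximum matching on $n$ servers can be maintained so that every task is started, and every server is assigned, only $O(\log^2 n)$ times.
For ordinary matchings this yields a deterministic algorithm that reassigns each server $O(\log^2 n)$ times, improving the bound $O(\sqrt n)$ of Bosek, Leniowski, Sankowski and Zych.
It also yields a randomized algorithm with the same bound for every vertex.
Bernstein, Holm and Rotenberg had proved this bound on average.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a set of servers is given and that tasks arrive one at a time, each with a list of the servers able to perform it.
A server works on one task only, so a schedule is a matching in a bipartite graph that is revealed on-line.
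If decisions are final, a deterministic algorithm can guarantee half of the optimum and no more.
Karp, Vazirani and Vazirani~\cite{KVV} showed that randomization raises this to $1-1/e$.

Kozik and Matecki~\cite{KM} proposed another way past $1/2$, the \emph{lazy approach}.
A new task is started on several servers, and later tasks may take some of them away.
The task counts as served as long as it keeps one.
They proved that the best deterministic ratio in this model is $1-\pi/\cosh(\frac{\sqrt3}{2}\pi)\approx0.588$.

To come close to the optimum, a scheduler must sometimes give a new server to an old task, and the computation then begins again.
The \emph{total} number of such changes is fairly well understood: Bernstein, Holm and Rotenberg~\cite{BHR} maintain a maximum matching of $n$ tasks with $O(n\log^2n)$ changes.
This bound promises little to an individual task or server.
Indeed, every deterministic algorithm that keeps a maximum matching, with one server per task, can be forced to restart a single task $n-1$ times.
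The adversary just keeps presenting tasks that need the server it is running on.

We show that the lazy approach removes this obstacle.
A deterministic lazy algorithm can maintain a maximum matching while every task is started $O(\log^2n)$ times and every server is assigned $O(\log^2n)$ times.
To serve a fraction $1-\varepsilon$ of the optimum, a budget of $O(\log^2(1/\varepsilon))$ per task and per server is enough, whatever the size of the graph.
Without laziness, a task needs a budget of order at least $1/\varepsilon$.

\subsection{Related work}

On-line matching with changes was introduced by Grove, Kao, Krishnan and Vitter~\cite{GKKV}.
For tasks with two neighbors they proved that $\Theta(n\log n)$ changes are necessary and sufficient.
Chaudhuri, Daskalakis, Kleinberg and Lin~\cite{CDKL} obtained $O(n\log n)$ for random arrival order and for forests.
Bosek, Leniowski, Sankowski and Zych~\cite{BLSZ} choose augmenting paths according to how often their servers have been used.
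In their algorithm every server is reassigned $O(\sqrt n)$ times, and to our knowledge this is the best published bound for a single server.
They also maintain a $(1-\varepsilon)$-approximate matching with $O(n/\varepsilon)$ changes in total.
The total bound $O(n\log^2n)$ of~\cite{BHR} was extended to matroid intersection by Buchbinder, Gupta, Hathcock, Karlin and Sarkar~\cite{BGHKS}.

Other papers impose hard budgets, on the changes of each edge~\cite{ADJ}, or on the changes at each vertex together with the length of augmenting paths~\cite{LS}; see also~\cite{BBPSZ}.
We do not limit the number of changes in one round, since no such limit is compatible with a maximum matching.

Our algorithm builds on several known ideas.
The balanced flows of~\cite{BHR}, viewed as market prices in~\cite{BGHKS}, measure how much spare capacity surrounds a server.
In~\cite{BHR} spare capacity is shown to give short augmenting paths.
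Proposition~\ref{prop:path} is a weighted form of that lemma with many sources, proved by region growing as in~\cite{LR}.
Weights that grow exponentially with use come from on-line routing~\cite{AAFPW}.
What we add is a potential in which a vertex that is often disturbed buys spare capacity, and in which a task turns this capacity into servers that it holds lazily.

\subsection{Problem definition}

Let $\alpha$ be a positive integer or $\infty$.
The \emph{$\alpha$-lazy matching game with restarts} is played by Builder and Scheduler on a finite set $D$ of servers.
A round consists of two moves:
\begin{enumerate}
\item Builder presents a task $u$ and its set of neighbors $N(u)\subseteq D$.
\item Scheduler chooses pairwise disjoint sets $m(x)\subseteq N(x)$, of size at most $\alpha$, for all tasks $x$ presented so far.
\end{enumerate}
If $m(x)$ contains a server $d$ that it did not contain after the previous round, then $d$ is \emph{assigned} and $x$ is \emph{started} in this round.
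Removing servers from a set costs nothing.
A task $x$ is \emph{served} if $m(x)\neq\emptyset$.
Choosing one server for each served task gives a matching.
The \emph{size} $n$ of the game is the size of a maximum matching in the graph presented so far.

The game of~\cite{KM} is the case in which a task can be started only in its own round.
For $\alpha=1$ we get ordinary on-line matching with changes.

For a strategy $\mathcal A$ of Scheduler, let $\operatorname{val}_{\mathcal A}(n)$ be the least number of tasks that $\mathcal A$ serves at the end of a game of size $n$.
Its \emph{competitive ratio} is $\liminf_{n\to\infty}\operatorname{val}_{\mathcal A}(n)/n$.
We write $\rho(\alpha,k)$ for the supremum of this ratio over deterministic strategies that start no task more than $k$ times.

\subsection{Main results}

In Section~\ref{sec:alg} we describe a deterministic algorithm $L$-\Alg{}, which depends on an integer $L\geq3$.

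\begin{theorem}\label{thm:main}
The algorithm $L$-\Alg{} uses sets of size at most $4^L$.
After every round, with $n$ denoting the current size of the game,
\begin{enumerate}
\item[(i)] at least $(1-7\cdot2^{-L})\,n$ tasks are served;
\item[(ii)] no task has been started more than $3000L^2$ times;
\item[(iii)] no server has been assigned more than $701L^2$ times, and at most $3n$ servers have been assigned at all.
\end{enumerate}
In particular, if $2^L>7n$, then $n$ tasks are served.
\end{theorem}

Since $n\leq\abs D$, the choice $L=\lceil\log_2(8\abs D)\rceil$ always maintains a maximum matching.
Together with the strategies for Builder in Section~\ref{sec:worst}, the theorem gives the following competitive ratios.

\begin{theorem}\label{thm:ratio}
For every $k\geq1$,
\[
2^{-4k-4}\;\leq\;1-\rho(\infty,k)\;\leq\;14\cdot2^{-\sqrt{k/3000}}.
\]
For finite $\alpha$, put $L=\max\{3,\lceil\log_2(\alpha k)\rceil\}$. Then
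\[
\frac1{\alpha k+1}\;\leq\;1-\rho(\alpha,k)\;\leq\;\frac{4300L^2}{\alpha k},
\]
where the last inequality assumes $k\geq6000L^2$.
\end{theorem}

So laziness and restarts multiply.
Up to a factor $O(\log^2(\alpha k))$, the fraction of lost tasks is $1/(\alpha k)$, as long as $\alpha$ is at most $2^{c\sqrt k}$ for a small constant $c>0$.

The lazy algorithm also gives new bounds for algorithms that are not lazy.

\begin{theorem}\label{thm:ordinary}
Let $\alpha=1$ and $L\geq3$.
\begin{enumerate}
\item[(a)] There is a deterministic algorithm satisfying (i) and (iii) of Theorem~\ref{thm:main}.
\item[(b)] There is a randomized algorithm that always satisfies (iii) and never starts a task more than $12000L^2$ times.
On any input fixed in advance, after each round it serves at least $(1-8\cdot2^{-L})\,n$ tasks in expectation.
If the final size $n$ satisfies $2^L>7n$, then with probability at least $1-ne^{-1500L^2}$ its matching is maximum after every round.
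\end{enumerate}
\end{theorem}

Part (a) lowers the bound of~\cite{BLSZ} for a single server from $O(\sqrt n)$ to $O(\log^2n)$.
It also lowers their total for $(1-\varepsilon)$-approximate matchings from $O(n/\varepsilon)$ to $O(n\log^2(1/\varepsilon))$.
Part (b) turns the average bound of~\cite{BHR} into a bound for every vertex.
All three theorems are proved in Section~\ref{sec:comp}.
We have not optimized the constants, and we make no claim about running time.

\section{Worst case scenarios for Scheduler}\label{sec:worst}

Fix some restrictions on Scheduler.
A \emph{trap of size $s$} is a strategy for Builder, on a finite set of servers, with the following properties.
Builder moves only when all of his tasks are served, and at every such moment he has a next move.
He presents at most $s$ tasks, and they can all be matched.
Scheduler may change the sets any number of times between two moves of Builder.

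\begin{claim}\label{claim:trap}
If there is a trap of size $s$, then every deterministic strategy obeying the restrictions has competitive ratio at most $1-1/s$.
\end{claim}

\begin{proof}
Builder takes $r$ disjoint copies of the trap.
As long as some copy has all of its tasks served, he moves in that copy.
The game ends with an unserved task in every copy.
Its size $n$ is the number of tasks, so $r\leq n\leq rs$, and at most $n-r\leq(1-1/s)n$ tasks are served.
Finally, $r$ can be arbitrarily large.
\end{proof}

\begin{prop}\label{prop:evict}
For finite $\alpha$ we have $\rho(\alpha,k)\leq1-1/(\alpha k+1)$.
\end{prop}

\begin{proof}
Take $\alpha k+1$ servers and present a task $u$ adjacent to all of them.
Whenever all tasks are served, present a task whose only neighbor is some server of $m(u)$.

Suppose that $j$ such tasks have been presented and all tasks are served.
These $j$ tasks occupy $j$ distinct servers, each of which was once in $m(u)$, and $m(u)$ contains a further server.
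In $k$ starts $u$ receives at most $\alpha k$ servers, so $j+1\leq\alpha k$.
Hence at most $\alpha k$ tasks follow $u$.
Their neighbors are distinct, and one server is left for $u$.
This is a trap of size $\alpha k+1$.
\end{proof}

The next strategy is the path doubling of~\cite{GKKV}.
We check that laziness does not defeat it.

\begin{prop}\label{prop:double}
Let $\alpha=\infty$.
A deterministic strategy that starts every task at most $k$ times, or assigns every server at most $k$ times, has competitive ratio at most $1-2^{-4k-4}$.
\end{prop}

\begin{proof}
Put $g=4k+4$ and take $2^g$ servers.
At the beginning of phase $j=0,\ldots,g-1$ the graph is a union of paths, each with $2^j$ servers and $\ell=2^j-1$ tasks.
Builder groups the paths in pairs.
He joins the pairs one after another, each by a new task adjacent to one end of each of the two paths.

The ends are chosen as follows.
Consider a path $d_0,u_1,d_1,\ldots,u_\ell,d_\ell$ whose tasks are all served.
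If the new task takes $d_0$ and all tasks are to be served, then each $u_i$ needs $d_i$.
If it takes $d_\ell$, then each $u_i$ needs $d_{i-1}$.
At most one $u_i$ holds both of its neighbors.
So for one of the two ends, at least $(\ell-1)/2$ tasks do not hold the server they would need.
Builder uses that end.
By the next moment at which all tasks are served, there have been at least $(\ell-1)/2=2^{j-1}-1$ starts and at least as many assignments.

If all tasks were served after the last move of the last phase, the number of starts and the number of assignments would both be at least
\[
\sum_{j=0}^{g-1}2^{g-j-1}\bigl(2^{j-1}-1\bigr)>(g-4)\,2^{g-2}=k\,2^g .
\]
There are $2^g$ servers and fewer than $2^g$ tasks, so this is impossible.
Thus we have a trap of size $2^g$.
\end{proof}

\section{The matching algorithm}\label{sec:alg}

Fix $L\geq3$ and put
\[
P=2^L,\qquad\Lambda=350L .
\]
A new task is \emph{accepted} if it can be matched together with all tasks accepted before.
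Other tasks are ignored.
Let $U$ be the set of accepted tasks.
The matchable sets of tasks form a matroid, so $\abs U$ is the current size $n$ of the game.

The algorithm keeps pairwise disjoint \emph{reserves} $h(u)\subseteq N(u)$ for $u\in U$.
They are internal data; the sets $m(u)\subseteq h(u)$ are derived from them at the end of a round.
A server in $h(u)$ is \emph{owned} by $u$, and a server in no reserve is \emph{free}.

Every vertex $v\in U\cup D$ has a \emph{weight} $q_v\geq0$ and a \emph{counter} $r_v\geq0$.
Every server has a \emph{price} $p_d\in[1,P]$.
Initially $q_d=r_d=0$ and $p_d=1$ for all $d\in D$.
The price of a task is $p_u=\min_{d\in N(u)}p_d$.
For $v\in U\cup D$ and $u\in U$ we put
\[
c_v=\frac{q_v}{p_v},\qquad y_v=\frac{q_v}{p_v^2},\qquad
\kappa_u=1+\Bigl\lfloor\frac{y_u}2\Bigr\rfloor,\qquad
\beta_u=\begin{cases}1&\text{if }h(u)\neq\emptyset,\\ 1/2&\text{if }h(u)=\emptyset.\end{cases}
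\]
One may think of $c_v$ as the cost of disturbing $v$, and of $y_v$ as the spare capacity that $v$ buys.
A task tries to keep $\kappa_u$ servers in its reserve.
It is \emph{full} if $\abs{h(u)}=\kappa_u$.
It is \emph{hungry} if $\abs{h(u)}<\kappa_u$ and $p_u<P$.

\subsection{Prices}
Prices are set with the help of the potential
\[
\Psi=\sum_{d\in D}\Bigl(p_d-1+\frac{q_d}{p_d}\Bigr)+\sum_{u\in U}\Bigl(\frac{q_u}{p_u}-\beta_u(p_u-1)\Bigr).
\]
The procedure \Upd{} has two steps.
First it replaces the prices by a minimizer of $\Psi$ over the box $\prod_{d\in D}[p_d,P]$.
Then it \emph{trims} the reserves: from each $h(u)$ with more than $\kappa_u$ elements it releases arbitrary servers until $\kappa_u$ remain.
Trimming never empties a reserve, so it does not change $\Psi$.
Hence \Upd{} never lowers a price and never raises $\Psi$.

\begin{claim}\label{claim:lower}
At all times
\[
\Psi\geq\sum_{v\in U\cup D}c_v+\frac12\sum_{u:\,h(u)=\emptyset}(p_u-1).
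\]
\end{claim}

\begin{proof}
Some matching covers $U$, and the price of a task is at most the price of its partner.
All prices are at least $1$, so $\sum_{d}(p_d-1)\geq\sum_u(p_u-1)$.
Substitute this in the definition of $\Psi$.
\end{proof}

\begin{claim}\label{claim:hall}
Consider the state after \Upd{}.
Let $B$ be a set of servers of price less than $P$, and let $X\subseteq U$ be such that all cheapest neighbors of every task of $X$ lie in $B$.
Then
\[
\sum_{d\in B}(1-y_d)\geq\sum_{u\in X}(\beta_u+y_u).
\]
In particular, $y_d\leq1$ whenever $p_d<P$.
\end{claim}

\begin{proof}
Raise the prices in $B$ by a small $\tau>0$.
The new vector is still in the box, so $\Psi$ does not decrease.
The price of every task of $X$ grows by exactly $\tau$.
The prices of other tasks do not fall, and the term of a task in $\Psi$ is a decreasing function of its price.
Thus the change of $\Psi$ is at most
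\[
\tau\Bigl(\sum_{d\in B}(1-y_d)-\sum_{u\in X}(\beta_u+y_u)\Bigr)+O(\tau^2),
\]
and the inequality follows.
For the last statement take $B=\{d\}$ and $X=\emptyset$.
\end{proof}

\subsection{Short paths}
Let $\theta\leq P$, and let $Z$ be a nonempty set of hungry tasks of price less than $\theta$.
A \emph{$(Z,\theta)$-walk} is a sequence
\[
u_0,d_1,u_1,d_2,\ldots,u_{l-1},d_l\qquad(l\geq1)
\]
in which $u_0\in Z$, every $d_i$ is a neighbor of $u_{i-1}$ of price less than $\theta$, and $d_i$ is owned by $u_i$ for $i<l$.
Its \emph{length} is $\sum_{i<l}\lambda(d_i)$, where for a server $d$ owned by $u$ we put
\[
\lambda(d)=y_d+\frac{y_u}{2\kappa_u}.
\]
The walk is a \emph{$(Z,\theta)$-path} if its tasks are distinct and $d_l$ is free.
To \emph{shift} along a path means to move each $d_i$ to the reserve of $u_{i-1}$.
This adds one server to $h(u_0)$ and keeps the sizes of all other reserves.

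\begin{prop}\label{prop:path}
Suppose that $S$ servers are owned after \Upd{}.
Then for all $Z$ and $\theta$ as above there is a $(Z,\theta)$-path of length at most $3\ln(1+4S/\abs Z)$.
\end{prop}

\begin{proof}
For a server $d$, let $\delta(d)$ be the least length of a $(Z,\theta)$-walk ending in $d$, or $\infty$ if there is none.
Let $R$ be the minimum of $\delta$ over free servers, with $R=\infty$ if no server is free.
If a task occurs twice in a walk, the part between its occurrences can be removed.
So it suffices to bound $R$.

For $0\leq t<R$ all servers of $B_t=\{d:\delta(d)\leq t\}$ are owned.
By Claim~\ref{claim:hall} and the definition of $\kappa_u$, they satisfy $\lambda(d)\leq2$.
Put
\[
I_t=\{d\in B_t:\delta(d)+\lambda(d)\leq t\},
\]
and let $X_t$ consist of $Z$ and the owners of the servers of $I_t$.
Every task of $X_t$ has price less than $\theta$, and all its neighbors of price less than $\theta$ lie in $B_t$.
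So Claim~\ref{claim:hall} applies to $B_t$ and $X_t$.
Since $\abs{I_t}\leq\sum_{u\in X_t}\abs{h(u)}$, it gives
\[
\abs{B_t\setminus I_t}\geq\sum_{d\in B_t}y_d+\sum_{u\in X_t}\bigl(\beta_u+y_u-\abs{h(u)}\bigr).
\]

We estimate the terms of the last sum.
If $h(u)=\emptyset$, the term is $1/2+y_u$.
If $h(u)\neq\emptyset$, it is at least $y_u/2$, because $\abs{h(u)}\leq\kappa_u\leq1+y_u/2$.
If in addition $u$ is hungry, it is at least $1+y_u/2$.
On the other hand, $\abs{h(u)}\leq\kappa_u$ implies
\[
\sum_{d\in I_t}\lambda(d)\leq\sum_{d\in B_t}y_d+\sum_{u\in X_t}\frac{y_u}2 .
\]
Therefore
\begin{equation}\label{eq:expand}
\abs{B_t\setminus I_t}\geq\sum_{d\in I_t}\lambda(d)+\frac{\abs Z}2 .
\end{equation}

Let $V(t)=\sum_{d\in B_t}\min\{\lambda(d),t-\delta(d)\}$.
This function is continuous and piecewise linear, $V(0)=0$, and its right derivative is $V'(t)=\abs{B_t\setminus I_t}$.
By~\eqref{eq:expand},
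\[
V(t)+\frac{\abs Z}2\leq\sum_{d\in I_t}\lambda(d)+2V'(t)+\frac{\abs Z}2\leq3V'(t).
\]
Hence $V(t)+\abs Z/2\geq e^{t/3}\abs Z/2$.
As $V(t)\leq2S$, every $t$ with $0\leq t<R$ satisfies $t\leq3\ln(1+4S/\abs Z)$.
\end{proof}

\subsection{One round}
Call a task \emph{active} if it is full and $q_u<P^2$.
For each task the algorithm also remembers a number $K_u$.
Algorithm~\ref{alg} shows the answer to an accepted task $x$.
All ties are broken by a fixed rule.

\begin{algorithm}[ht]
\caption{$L$-\Alg{}$(x)$}\label{alg}
add $x$ to $U$ with $q_x:=1$, $r_x:=0$, $K_x:=0$ and $h(x):=m(x):=\emptyset$\;
\Upd{}\;
\While{more than $n/P$ tasks are hungry}{
  choose $\theta\in\{2,4,\ldots,P\}$ for which the set $Z$ of hungry tasks with price in $[\theta/2,\theta)$ is largest\;
  shift along a shortest $(Z,\theta)$-path $u_0,d_1,\ldots,u_{l-1},d_l$\;
  \lFor{$i=1,\ldots,l-1$}{$r_{u_i}:=r_{u_i}+1/\kappa_{u_i}$ and $r_{d_i}:=r_{d_i}+1$}
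  \leIf{$q_{d_l}=0$}{$q_{d_l}:=1$}{$r_{d_l}:=r_{d_l}+1$}
  \lForEach{vertex $v$ with $r_v\geq\Lambda$}{$q_v:=2q_v$ and $r_v:=0$}
  \Upd{}\;
}
\ForEach{$u\in U$}{
  $m(u):=m(u)\cap h(u)$\;
  \lIf{$u$ is active and $\abs{m(u)}\leq K_u/2$}{$m(u):=h(u)$ and $K_u:=\abs{h(u)}$}
}
\end{algorithm}

The assignment $m(u):=h(u)$ in the last line is called a \emph{refresh} of $u$.
A task can be started only by a refresh.
At the end of a round every active task has $\abs{m(u)}>K_u/2$, so it is served.
The loop tolerates $n/P$ hungry tasks.
This makes $Z$ large, and so the paths have length $O(L)$ rather than $O(\log n)$.

An \emph{epoch} of a vertex $v$ is a maximal interval of time in which $q_v$ has a fixed positive value.
Prices never fall, which has the following consequences.

\begin{claim}\label{claim:epoch}
During an epoch of $v$, the number $c_v$ does not increase.
During an epoch of a task $u$, the number $\kappa_u$ does not increase.
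If $u$ is full after some \Upd{}, in particular if it has just been trimmed, then it is full after every later \Upd{} of the same epoch.
\qed
\end{claim}

\section{Competitiveness of the algorithm}\label{sec:comp}

\subsection{The potential stays small}

\begin{prop}\label{prop:potential}
After every \Upd{} we have $\Psi\leq\frac52n$, and at most $3n$ shifts have been made since the beginning of the game.
In particular, every round terminates.
\end{prop}

\begin{proof}
Define the \emph{cost} of a shift as
\[
\sum_{i=1}^{l}c_{d_i}+\sum_{i=1}^{l-1}\frac{c_{u_i}}{\kappa_{u_i}},
\]
and its \emph{price} as $p_{u_0}$, both evaluated when the path is chosen.
We prove the proposition by induction on time, together with the statement
\begin{itemize}
\item[($\star$)] the cost of every shift is at most $25L$ times its price.
\end{itemize}

Suppose that ($\star$) holds for all shifts made so far.
We use three sums:
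\begin{itemize}
\item $A$ is the total price of the shifts in which $h(u_0)$ was empty;
\item $E$ is the total price of the other shifts;
\item $W$ is the sum, over all doublings of weights, of the value of $c_v$ just before $q_v$ is doubled.
\end{itemize}

\emph{Doublings are paid for by costs.}
An epoch that ends with a doubling of $q_v$ raises $r_v$ by at least $\Lambda$.
A shift that raises $r_v$ by $\tau$ has the term $\tau c_v$ in its cost.
By Claim~\ref{claim:epoch}, this $c_v$ is at least the value counted in $W$.
So $\Lambda W\leq25L(A+E)$, that is,
\begin{equation}\label{eq:W}
14W\leq A+E .
\end{equation}

\emph{Larger reserves are paid for by doublings.}
In the first epoch of a task $u$ we have $\kappa_u=1$, so no shift starting at $u$ contributes to $E$.
Consider a later epoch, with weight $q$, which began when the price of $u$ was $p_0$.
The doubling that began it contributed $q/(2p_0)$ to $W$.
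Suppose that a shift starts at $u$ in this epoch, when $\abs{h(u)}=j\geq1$ and $p_u=p$.
Then $j\leq\kappa_u-1\leq q/(2p^2)$.
Hence $p\leq\sqrt{q/(2j)}$ and $j\leq J:=q/(2p_0^2)$.
By Claim~\ref{claim:epoch}, the reserve of $u$ is not trimmed between two such shifts, so their values of $j$ are distinct.
Their total price is therefore at most
\[
\sqrt{\frac q2}\sum_{1\leq j\leq J}\frac1{\sqrt j}\leq2\sqrt{\frac{qJ}2}=2\cdot\frac q{2p_0}.
\]
Thus $E\leq2W$, and~\eqref{eq:W} gives
\begin{equation}\label{eq:EW}
E\leq2W,\qquad 12W\leq A .
\end{equation}

\emph{Changes of the potential.}
Each task starts at most one shift with an empty reserve, and every price is at least $1$.
So the number of shifts is at most $n+E$.
Initially $\Psi=0$, and \Upd{} does not raise it.
It changes in four other ways:
\begin{itemize}
\item accepting a task adds at most $1$;
\item changing a weight $q_d$ from $0$ to $1$ adds at most $1$, and happens at most once per shift;
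\item doubling $q_v$ adds $c_v$;
\item giving a task $u$ its first server changes $\beta_u$, and subtracts $(p_u-1)/2$.
\end{itemize}
Using~\eqref{eq:EW} we obtain
\[
\Psi\leq n+(n+E)+W-\frac{A-n}2\leq\frac52n+3W-\frac A2\leq\frac52n-\frac A4 .
\]
In particular $\Psi\leq\frac52n$.
By Claim~\ref{claim:lower} we have $\Psi\geq0$, so $A\leq10n$.
Then $E\leq A/6\leq2n$, and there have been at most $3n$ shifts.

\emph{The next shift.}
It remains to verify ($\star$) for the next shift.
By Claim~\ref{claim:lower} and $y_u\leq c_u$, the number of owned servers satisfies
\[
S\leq\sum_{u\in U}\kappa_u\leq n+\frac\Psi2\leq\frac94n .
\]
There are $L$ choices of $\theta$, so $\abs Z>n/(PL)$.
By Proposition~\ref{prop:path}, the chosen path has length at most $3\ln(1+9L2^L)$, which is at most $6L$ for $L\geq3$.
All vertices of the path have price less than $\theta$, and $c_v=p_vy_v$.
Thus $c_{d_i}+c_{u_i}/\kappa_{u_i}\leq2\theta\lambda(d_i)$ for $1\leq i<l$, and $c_{d_l}\leq\theta$ by Claim~\ref{claim:hall}.
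The cost is therefore at most $\theta(12L+1)$.
Since $\theta\leq2p_{u_0}$, this is at most $25Lp_{u_0}$.
\end{proof}

\subsection{Served tasks}
We prove Theorem~\ref{thm:main}(i) by counting the tasks of $U$ that are not active at the end of a round.
At most $n/P$ of them are hungry.
Let $u$ be any other one.
If $q_u\geq P^2$, then $c_u\geq P$.
Otherwise $u$ is neither full nor hungry, so $p_u=P$.
Then $y_u<1$ and $\kappa_u=1$, whence $h(u)=\emptyset$.
In both cases $u$ contributes at least $(P-1)/2$ to the bound in Claim~\ref{claim:lower}.
By Proposition~\ref{prop:potential}, the number of tasks that are not active is at most
\begin{equation}\label{eq:inactive}
\frac nP+\frac{5n}{P-1}\leq\frac{7n}P ,
\end{equation}
where we used $P\geq8$.
All active tasks are served, which gives (i).

\subsection{Starts of a task}
Fix a task $u$.
At each of its refreshes $q_u$ is one of the $2L$ numbers $1,2,\ldots,2^{2L-1}$.
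Hence $\kappa_u\leq1+P^2/2\leq4^L$ in these epochs, which bounds the size of $m(u)$.

At most $2L-1$ pairs of consecutive refreshes have a doubling of $q_u$ between them.
Consider two consecutive refreshes in the same epoch.
By Claim~\ref{claim:epoch}, the task stays full between them.
Let $K=\abs{h(u)}$ at the first one.
By the second one, at least $K/2$ of these servers have left $h(u)$, each by a shift or by trimming.

Suppose that at least $K/4$ left by shifts.
Each such shift raised $r_u$ by $1/\kappa_u\geq1/K$, so $r_u$ grew by at least $1/4$.
This happens for at most $4\Lambda$ pairs in one epoch.

Otherwise at least $K/4$ servers left by trimming, and $\kappa_u$ fell to at most $3K/4$.
As $1\leq\kappa_u\leq4^L$, this happens for at most $\log_{4/3}4^L<5L$ pairs in one epoch.

Altogether, the number of refreshes of $u$ is at most
\begin{equation}\label{eq:refresh}
1+(2L-1)+2L(4\Lambda+5L)=2810L^2+2L\leq3000L^2 .
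\end{equation}
This proves Theorem~\ref{thm:main}(ii).

\subsection{Assignments of a server}
A server enters $m(u)$ only if it is in $h(u)$, and it leaves $m(u)$ only after leaving $h(u)$.
It enters a reserve only by a shift.
So a server $d$ is assigned at most as many times as it occurs in shifts.

Whenever $d$ occurs in a shift we have $p_d<P$, and Claim~\ref{claim:hall} gives $q_d\leq p_d^2<2^{2L}$.
Thus every occurrence after the first falls in one of $2L$ epochs.
An epoch contains at most $\Lambda$ of them, so $d$ is assigned at most $1+2L\Lambda\leq701L^2$ times.

In each shift only the last server can be one that was never owned before.
By Proposition~\ref{prop:potential}, at most $3n$ servers are ever assigned.
This completes the proof of Theorem~\ref{thm:main}.

\subsection{Competitive ratio}
We now prove Theorem~\ref{thm:ratio}.
The two lower bounds on $1-\rho$ are Propositions~\ref{prop:double} and~\ref{prop:evict}.
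For the upper bound with $\alpha=\infty$, apply Theorem~\ref{thm:main} with $L=\lfloor\sqrt{k/3000}\rfloor$.
If this number is less than $3$, the claimed bound exceeds $1$ and there is nothing to prove.

For finite $\alpha$, Scheduler simulates $L$-\Alg{} and plays subsets $m'(u)\subseteq m(u)$.
After each round he replaces $m'(u)$ by $m'(u)\cap m(u)$.
If this set is empty and $m(u)$ is not, he starts $u$ on $\min\{\alpha,\abs{m(u)}\}$ servers of $m(u)$.
A server enters $m'(u)$ at most once during each of its stays in $m(u)$, so (iii) of Theorem~\ref{thm:main} remains true.
The same tasks are served as before.
For $\alpha=1$ this proves Theorem~\ref{thm:ordinary}(a).

Now let Scheduler also refuse to start any task more than $k$ times.
Call a start \emph{short} if it uses fewer than $\alpha$ servers.
After a short start we have $m'(u)=m(u)$ until the next refresh of $u$.
By~\eqref{eq:refresh}, a task therefore has at most $3000L^2\leq k/2$ short starts.
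By (iii), all tasks together have at most $3n\cdot701L^2/\alpha$ other starts.
So at most $4206L^2n/(\alpha k)$ tasks use up their $k$ starts.
Since $2^L\geq\alpha k$, the number of accepted tasks that are not served is at most
\[
\frac{7n}{2^L}+\frac{4206L^2n}{\alpha k}\leq\frac{4300L^2}{\alpha k}\,n .
\]
This proves Theorem~\ref{thm:ratio}.

\subsection{Randomization in place of laziness}
It remains to prove Theorem~\ref{thm:ordinary}(b).
The input is fixed in advance, so the play of $L$-\Alg{} is fixed too.
Scheduler keeps sets $m'(u)\subseteq m(u)$ of size at most one.
After each round he replaces $m'(u)$ by $m'(u)\cap m(u)$.
If this set is empty and $u$ is active, he \emph{picks} a uniformly random server of $m(u)$ and starts $u$ on it.
As before, (iii) remains true.

Fix $u$ and put $T=3000L^2$.
By~\eqref{eq:refresh}, the refreshes of $u$ begin at most $T$ periods, each lasting until the next refresh or the end of the game.
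In one period, $m(u)$ begins with some number $K$ of servers and then only shrinks.
In the last round of the period in which $u$ is active, $m(u)$ still has more than $K/2$ servers.
Call a pick \emph{good} if it is one of them.
Given all earlier picks, a pick is good with probability at least $1/2$.
A good pick is the last pick of its period, so there are at most $T$ good picks.
By Hoeffding's inequality, the probability that $u$ needs more than $4T$ picks is at most
\[
\Pr\bigl[\operatorname{Bin}(4T,\tfrac12)\leq T\bigr]\leq e^{-T/2}.
\]

Scheduler abandons every task that needs more than $4T=12000L^2$ picks.
All other active tasks are served.
By~\eqref{eq:inactive} and $e^{-T/2}\leq2^{-L}$, the expected number of served tasks is at least $(1-8\cdot2^{-L})n$.
If $2^L>7n$, then~\eqref{eq:inactive} shows that all accepted tasks are active after every round.
The matching is then always maximum unless some task is abandoned, and this has probability at most $ne^{-T/2}$.

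\section{Conclusion and remarks}

Without restarts, the lazy approach improves the deterministic ratio by a constant~\cite{KM}.
With $k$ starts per task, it reduces the fraction of lost tasks from roughly $1/k$ to at most $2^{-\Omega(\sqrt k)}$.
We have not determined the exponent.
Our budget is a product of two factors of order $L$: the length of a path and the number of epochs.
Proposition~\ref{prop:double} shows only that one such factor is needed.

\begin{problem}
What is the order of growth of $-\log(1-\rho(\infty,k))$? It lies between $\sqrt k$ and $k$.
\end{problem}

Because of its constants, Theorem~\ref{thm:main} says nothing for small $k$.
Exact values, like those of~\cite{KM}, would be interesting already for one restart.

\begin{problem}
What is $\rho(\infty,2)$?
\end{problem}

Finally, the lazy approach originates in Felsner's adaptive chain partition game~\cite{Fel}.
There an old point can never receive a new chain, so our method does not apply, and the question about that game recalled in~\cite{KM} is not settled here.

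\begin{thebibliography}{99}

\bibitem{ADJ}
S.~Angelopoulos, C.~D\"urr, and S.~Jin.
Online maximum matching with recourse.
arXiv:1801.03462, 2018.

\bibitem{AAFPW}
J.~Aspnes, Y.~Azar, A.~Fiat, S.~Plotkin, and O.~Waarts.
On-line routing of virtual circuits with applications to load balancing and machine scheduling.
\emph{J.~ACM}, 44(3):486--504, 1997.

\bibitem{BBPSZ}
J.~Baligacs, B.~Bosek, P.~Putra, M.~Soko{\l}owski, and A.~Zych-Pawlewicz.
A tight lower bound for malicious online bipartite matching with limited recourse budget.
arXiv:2608.22524, 2026.

\bibitem{BHR}
A.~Bernstein, J.~Holm, and E.~Rotenberg.
Online bipartite matching with amortized $O(\log^2n)$ replacements.
\emph{J.~ACM}, 66(5), 2019. arXiv:1707.06063.

\bibitem{BLSZ}
B.~Bosek, D.~Leniowski, P.~Sankowski, and A.~Zych.
Online bipartite matching in offline time.
In \emph{Proc. FOCS}, 2014.

\bibitem{BGHKS}
N.~Buchbinder, A.~Gupta, D.~Hathcock, A.~R. Karlin, and S.~Sarkar.
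Maintaining matroid intersections online.
arXiv:2309.10214, 2023.

\bibitem{CDKL}
K.~Chaudhuri, C.~Daskalakis, R.~D. Kleinberg, and H.~Lin.
Online bipartite perfect matching with augmentations.
In \emph{Proc. INFOCOM}, 2009.

\bibitem{Fel}
S.~Felsner.
On-line chain partitions of orders.
\emph{Theoret. Comput. Sci.}, 175(2):283--292, 1997.

\bibitem{GKKV}
E.~F. Grove, M.-Y. Kao, P.~Krishnan, and J.~S. Vitter.
Online perfect matching and mobile computing.
In \emph{Proc. WADS}, 1995.

\bibitem{KVV}
R.~M. Karp, U.~V. Vazirani, and V.~V. Vazirani.
An optimal algorithm for on-line bipartite matching.
In \emph{Proc. STOC}, 1990.

\bibitem{KM}
J.~Kozik and G.~Matecki.
A lazy approach to on-line bipartite matching.
arXiv:1410.3764, 2014.

\bibitem{LR}
T.~Leighton and S.~Rao.
Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms.
\emph{J.~ACM}, 46(6):787--832, 1999.

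\bibitem{LS}
M.~Llancam\'an and J.~A. Soto.
Deterministic online matching under short augmenting paths and restricted vertex reassignments.
arXiv:2609.19001, 2026.

\end{thebibliography}

\end{document}
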